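\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\injrad}{injrad}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ev}{ev}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[On short loops and the injectivity radius conjecture]{On short loops and the Hofer geometry injectivity radius conjecture}
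\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Savelyev showed that on a closed surface the Hamiltonian loops of small positive Hofer length form a contractible space. We study longer loops and higher dimensions. For the two-sphere we find the homotopy type of every sublevel set of the length functional. In each even dimension at least four we exhibit a closed symplectic manifold whose Hamiltonian group contains essential two-spheres in arbitrarily small Hofer balls. This disproves the injectivity radius conjecture of Lalonde and Savelyev, in both its strong and its weak form. In each even dimension at least six we also obtain non-contractible loops of arbitrarily small Hofer length. Thus Hofer's pseudo-norm on the universal cover of the Hamiltonian group of a closed manifold can be degenerate.
\end{abstract}

\maketitle

\section{Introduction}

In a compact Finsler manifold, small balls and short loops carry no topology. Lalonde and Savelyev \cite{LS} conjectured that the same holds for the Hofer metric on $\Ham(M,\omega)$, for every closed symplectic manifold $M$. The \emph{strong} form of their conjecture says that sufficiently small Hofer balls about the identity are contractible. The \emph{weak} form says that their inclusions into $\Ham(M,\omega)$ are null-homotopic, in the $C^\infty$ topology. Savelyev \cite{S} proved a loop space version for surfaces, using foliations by holomorphic spheres.

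In this note we extend Savelyev's theorem for the sphere to loops of all lengths. We then show that all three versions of the conjecture fail in every dimension above two.

The main new ingredient is an elementary source of Hamiltonian fibrations with small curvature. We blow up four points of the plane that move on a small three-sphere around a collinear configuration. The K\"ahler form degenerates at the collinear configuration, so the resulting fibration has a chance to be non-trivial. The curvature stays bounded there, so the holonomy becomes Hofer small as the three-sphere shrinks.

\subsection{Statements}
A path $\gamma$ in $\Ham(M,\omega)$ has a generating function $H_t$ of mean zero, with the convention $\omega(X_t,\cdot)=-dH_t$. Its positive Hofer length and its Hofer length are
\[
L^+(\gamma)=\int_0^1\max_M H_t\,dt,\qquad
L(\gamma)=\int_0^1\big(\max_M H_t-\min_M H_t\big)\,dt\ \geq\ L^+(\gamma).
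\]

\begin{notation}
We write $\Omega\Ham(M)$ for the space of smooth loops $\R/\Z\to\Ham(M,\omega)$ based at $\id$, with the $C^\infty$ topology, and $\Omega^c\Ham(M)$ for the open subset $\{L^+<c\}$.
\end{notation}

\begin{definition}[\cite{S}]
The number $\injrad_{\Omega,+}(M)$ is the supremum of those $c\geq0$ for which $\Omega^{c'}\Ham(M)$ is contractible whenever $0<c'\leq c$.
\end{definition}

Put $\hbar=\area(S^2,\omega)$. The main theorem of \cite{S} states that $\injrad_{\Omega,+}$ equals $\hbar/2$ for the sphere and is infinite for surfaces of positive genus. It is also shown there that the contractible loops in $\Omega^c\Ham(S^2)$ form a contractible space for $c\leq\hbar$. At larger $c$, some sublevel sets were known to have non-trivial higher rational homotopy groups \cite{S2}.

By James \cite{J}, $\Omega S^3$ is homotopy equivalent to a complex with one cell in each even dimension. Let $S^2_m$ be the $2m$-skeleton of this complex. Thus $S^2_{-1}$ is empty, $S^2_0$ is a point, and $S^2_1=S^2$.

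\begin{theorem}\label{thm:sphere}
Let $c>0$, and let $m\geq 0$ be the integer with $m\hbar/2<c\leq(m+1)\hbar/2$. Then
\[
\Omega^c\Ham(S^2)\ \simeq\ S^2_m\sqcup S^2_{m-1},
\]
where the term of even index corresponds to the contractible loops. Moreover, the inclusion of the subspace $\Omega^cSO(3)$ of loops of rotations is a homotopy equivalence.
\end{theorem}

The cases $m=0,1$ contain the results of \cite{S} on the sphere that were just quoted.

For the next theorem, $X$ is $\CP^2$ blown up at four points, with the K\"ahler form constructed in Section~\ref{sec:short}. A line has area $4$ and each exceptional curve has area $1$.

\begin{theorem}\label{thm:short}
Let $(N,\omega_N)$ be a closed connected symplectic manifold of dimension $2n\geq0$, such that $\omega_N$ has integer periods on spheres. Let $M=X\times N$.
\begin{enumerate}
\item The group $\pi_2\Ham(M)=\pi_1\Omega\Ham(M)$ has an element of infinite order which, for every $\epsilon>0$, is represented by a circle of loops that all have $L<\epsilon$.
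\item Suppose that $n\geq1$ and that $u\cup v\cup[\omega_N]^{n-1}\neq0$ for some $u,v\in H^1(N;\R)$. Then $\pi_1\Ham(M)$ has an element of infinite order which, for every $\epsilon>0$, is represented by a loop with $L<\epsilon$.
\end{enumerate}
\end{theorem}

\subsubsection{Consequences for the Hofer metric}
A based loop with $L<\epsilon$ lies in the Hofer ball of radius $\epsilon$. So part (1), with $N=\CP^n$, gives:

\begin{corollary}
In every even dimension at least four there is a closed simply connected symplectic manifold $M$ with $\injrad_{\Omega,+}(M)=0$, for which no Hofer ball of positive radius is null-homotopic in $\Ham(M)$. In particular, both forms of the Lalonde--Savelyev conjecture are false.
\end{corollary}

Combined with \cite{S}, this shows that two is the only dimension in which $\injrad_{\Omega,+}$ is always positive.

Taking the infimum of $L$ over a homotopy class of paths defines a pseudo-norm on the universal cover of $\Ham(M)$. Whether it is a norm for all closed $M$ is discussed in \cite[\S1.1]{McD} and recorded as open in \cite{PS}. Part (2), with $N$ a torus, gives a negative answer.

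\begin{corollary}
For $n\geq1$, Hofer's pseudo-norm on the universal cover of $\Ham(X\times T^{2n})$ vanishes on an infinite cyclic subgroup.
\end{corollary}

\begin{remark}
Two questions are not settled here: whether small Hofer balls in the Hamiltonian group of a closed surface are contractible (for $S^2$, even in the weak sense), and whether arbitrarily short non-contractible loops exist in dimension four.
\end{remark}

\section{Proof of Theorem \ref{thm:sphere}}

Normalize $\hbar=1$, and let $\sigma$ be the Fubini--Study form of area one on $\CP^1$. If a closed $2$-form on a fiber bundle is non-degenerate on the fibers, we call the orthogonal complements of the fibers \emph{horizontal}. Parallel transport for this connection preserves the forms on the fibers.

Let $\mathcal D$ be the group of orientation preserving diffeomorphisms of $S^2$. By the theorems of Smale \cite{Sm} and Moser, the inclusions $SO(3)\subset\Ham(S^2)\subset\mathcal D$ are homotopy equivalences. The stabilizer of a point in $\mathcal D$ is therefore homotopy equivalent to a circle.

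Cover $\CP^1$ by $D_0=\{|z|\leq2\}$ and $D_\infty=\{|z|\geq1/2\}$. Let $\Lambda$ be the space of smooth maps $g:D_0\cap D_\infty\to\mathcal D$ with $g(1)=\id$. Gluing $(z,x)\in D_\infty\times S^2$ to $(z,g(z)x)\in D_0\times S^2$ gives a bundle $P_g\to\CP^1$, and these bundles form a locally trivial family over $\Lambda$.

We regard a loop $\gamma$ as the element $re^{2\pi i\theta}\mapsto\gamma(\theta)$ of $\Lambda$. The inclusion $\Omega\Ham(S^2)\subset\Lambda$ is then a weak equivalence. The space $\Lambda$ has two components, each equivalent to $\Omega S^3$. Sections of $P_g$ have even self-intersection over the component of contractible loops, and odd self-intersection over the other.

Let $\mathcal K$ be the group of pairs of smooth maps $k_0:D_0\to\mathcal D$ and $k_\infty:D_\infty\to\mathcal D$ with $k_0(1)=k_\infty(1)$. It acts by changing the two trivializations, and $\mathcal K\simeq\mathcal D$.

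Let $\cY^c$ be the space of pairs $(g,\tau)$, where $\tau$ is a symplectic form on $P_g$ that is positive on the fibers, gives them area one, and has $\int\tau^2=2c$. For any section $C$ we then have
\begin{equation}\label{eq:area}
\int_C\tau=c+\tfrac12\,C\cdot C .
\end{equation}

\begin{lemma}\label{lem:forms}
The spaces $\Omega^c\Ham(S^2)$ and $\cY^c$ are weakly equivalent, compatibly with their maps to $\Lambda$.
\end{lemma}

\begin{proof}
Call $(g,\tau)\in\cY^c$ \emph{radial} if, in both charts, $\tau$ restricts to $\omega$ on the fibers and the curves $\{\arg z=\mathrm{const}\}\times\{x\}$ are horizontal. Let $\mathcal R^c$ be the space of radial pairs.

Take any $(g,\tau)\in\cY^c$ and a symplectomorphism from $(S^2,\omega)$ to the fiber over $1$. Transport it along the positive real axis to $0$ and to $\infty$, and from there along all rays. This gives the unique pair of trivializations that extends the chosen symplectomorphism and makes $(g,\tau)$ radial. Hence $\cY^c\cong\mathcal K\times_{\Ham(S^2)}\mathcal R^c$, a bundle with fiber $\mathcal R^c$ over the weakly contractible space $\mathcal K/\Ham(S^2)$. So the inclusion $\mathcal R^c\subset\cY^c$ is a weak equivalence.

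In a radial pair, $g$ is a loop $\gamma$ in $\Ham(S^2)$, and the first chart extends over $\C$. There
\[
\tau=\omega-d(K\,d\theta)+f(r,\theta)\,dr\wedge d\theta ,
\]
where $K$ has mean zero on each fiber, $K\to0$ as $r\to0$, and $K$ tends to the generating function $H$ of $\gamma$ as $r\to\infty$. Since $\tau^2=2(f-\partial_rK)\,dr\wedge d\theta\wedge\omega$, we have $\partial_rK<f$ and $\int f\,dr\,d\theta=c$. Integrating gives $L^+(\gamma)<c$.

Conversely, suppose $L^+(\gamma)<c$. Choose a smooth function $h(\theta)>\max H_\theta$ with $\int h<c$, and a non-decreasing $\eta(r)$ equal to $0$ near $0$ and to $1$ near $\infty$. Then $K=\eta H$ and $f\,dr\wedge d\theta=\eta'h\,dr\wedge d\theta+(c-\int h)\sigma$ define a radial form. The same choices work for nearby loops. The radial forms over a fixed $\gamma$ make up a convex set. So $\mathcal R^c\to\Omega^c\Ham(S^2)$ has a section, by a partition of unity, and is a homotopy equivalence.
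\end{proof}

Call an almost complex structure $J$ on $P_g$ \emph{fibered} if the projection is holomorphic and $J$ induces the given orientation of the fibers. With respect to any connection,
\begin{equation}\label{eq:J}
J=\begin{pmatrix} j&\nu\\0&i\end{pmatrix},
\end{equation}
where $j$ is a complex structure on the fibers and $\nu$ is antilinear. So the space $\cZ$ of pairs $(g,J)$ with $J$ fibered is a bundle over $\Lambda$ with contractible fibers.

\begin{lemma}\label{lem:type}
For each $(g,J)\in\cZ$ there is a unique $k\geq0$, called the \emph{type}, such that some holomorphic section has self-intersection $-k$. If $k>0$ this section is unique. If $k=0$ there is exactly one such section through each point. The structure $J$ is tamed by some $\tau$ with $(g,\tau)\in\cY^c$ if and only if $k<2c$.
\end{lemma}

\begin{proof}
Take a closed form that is positive on the fibers and gives them area one. Adding a large multiple of $\sigma$, we get a form $\tau_0$ taming $J$.

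Let $q\geq-1$ have the parity of the self-intersections of sections of $P_g$. The Gromov--Witten invariant counting spheres in the class of a section of square $q$ through $q+1$ points equals $1$, as one sees on $\CP^1\times\CP^1$ and on the one point blow-up of $\CP^2$. So any $q+1$ points lie on a stable $J$-holomorphic curve in this class. Since the projection is holomorphic, the curve consists of a section of square $q-2d$ and $d\geq0$ fibers, counted with multiplicity.

Taking $q\in\{-1,0\}$ gives a holomorphic section $C$ with $C\cdot C=-k\leq0$. By positivity of intersections, two distinct holomorphic sections satisfy
\begin{equation}\label{eq:pos}
0\leq C'\cdot C''=\tfrac12(C'\cdot C'+C''\cdot C'').
\end{equation}
This gives all the uniqueness statements. If $k=0$, it also forces $d=0$ for $q=0$, so there is a section of square zero through each point.

If $\tau$ tames $J$, then $k<2c$ by \eqref{eq:area}. For the converse we first find a holomorphic section $C_+$ of square $+k$. If $k=0$, take $C$. Otherwise take $q=k$, and choose the $k+1$ points in distinct fibers and off $C$. The section component cannot be $C$, because the remaining $k$ fibers could not contain all the points. So \eqref{eq:pos} gives $d=0$.

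A real linear Cauchy--Riemann operator on a line bundle of degree at least $-1$ over $S^2$ is onto, and one on a line bundle of negative degree is injective \cite[Appendix C]{MS}. Apply the first statement to the normal bundle of $C_+$, and to its sections vanishing at a given point. It follows that the holomorphic sections near $C_+$ form a manifold $\mathcal S$, and that the evaluation $\mathcal S\times\CP^1\to P_g$ is a submersion.

Average the currents of integration over these sections against a smooth, compactly supported probability density on $\mathcal S$. The result is a smooth closed form $\vartheta$ dual to $C_+$. At each point $p$, it is an average of pull-backs of positive area forms on the complex lines $T_pP_g/T_pC'$, for $p\in C'\in\mathcal S$. Hence $\vartheta(\xi,J\xi)\geq0$ for all $\xi$. For $0<\epsilon<1$ and $\delta>0$, the form $\tau=(1-\epsilon)\vartheta+\epsilon\tau_0+\delta\sigma$ therefore tames $J$, and
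\[
\int\tau^2=(1-\epsilon)k+\epsilon\int\tau_0^2+2\delta .
\]
If $k<2c$, we can choose $\epsilon$ and $\delta$ to make this equal to $2c$.
\end{proof}

Write $\cZ_k$ for the set of pairs of type $k$, and define $\cZ_{\leq k}$ and $\cZ_{<2c}$ similarly. The last two are open, because taming is an open condition.

The space of triples $(g,\tau,J)$, with $(g,\tau)\in\cY^c$ and $J$ fibered and tamed by $\tau$, projects onto $\cY^c$ and onto $\cZ_{<2c}$. The fibers of the second projection are convex. Those of the first are contractible: for the connection defined by $\tau$, the tame structures \eqref{eq:J} have $j$ arbitrary and $\nu$ in a convex neighborhood of $0$. Each projection is the restriction of a bundle projection to an open set, hence a Serre microfibration. A Serre microfibration with contractible fibers is a weak equivalence \cite[Lemma 2.2]{W}. With Lemma~\ref{lem:forms} we obtain a weak equivalence
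\begin{equation}\label{eq:model}
\Omega^c\Ham(S^2)\simeq\cZ_{<2c},
\end{equation}
compatible with the maps to $\Lambda$.

\begin{lemma}\label{lem:strata}
For $k\geq2$, $\cZ_k$ is a closed submanifold of $\cZ_{\leq k}$ of codimension $2k-2$. The space $\cZ_0$ is weakly contractible, and $\cZ_k$ is weakly equivalent to $S^2$ for $k\geq1$.
\end{lemma}

\begin{proof}
Suppose that a sequence in $\cZ_k$ converges in $\cZ_k$. A Gromov limit of the sections of square $-k$ contains a section of square $-k-2d$, so $d=0$ and there is no bubbling. Hence this section depends continuously on the point of $\cZ_k$. For $k=0$ we mean the section through a fixed point $x_0$ of the fiber over $1$.

Let $k\geq2$, and let $(g,J)\in\cZ_k$ have section $C$. The normal Cauchy--Riemann operator of $C$ is injective, with cokernel of dimension $2k-2$. Choose a complement $Y$ to its image, consisting of smooth forms, and trivialize the relevant bundles near $(g,J,C)$. By the implicit function theorem, for each nearby $(g',J')$ there is a unique section $C'$ near $C$ with $\bar\partial_{J'}C'\in Y$. By the previous paragraph, $\cZ_k$ is locally the zero set of the smooth map $(g',J')\mapsto\bar\partial_{J'}C'\in Y$. This map is a submersion, since varying $\nu$ changes $\bar\partial_JC$ by an arbitrary vertical $(0,1)$-form. The set $\cZ_k$ is closed in $\cZ_{\leq k}$ because $\cZ_{\leq k-1}$ is open.

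Now map $\cZ_k$ to the space of pairs $(g,C)$, where $C$ is a smooth section of square $-k$, required to pass through $x_0$ if $k=0$. The action of $\mathcal K$ shows that this map is locally trivial. Its fiber consists of all fibered $J$ that make $C$ holomorphic. This is an affine condition on $\nu$, so the fiber is contractible.

In the two charts, $C$ is a pair of maps $u_0:D_0\to S^2$ and $u_\infty:D_\infty\to S^2$ that agree at $1$. Such pairs form a space equivalent to $S^2$, and a contractible space if the value at $1$ is prescribed. The action of $\mathcal K$ shows that $(g,C)\mapsto(u_0,u_\infty)$ is a fibration. Before we fix the square of $C$, its fiber over a constant pair is the space of based maps from the annulus to the stabilizer of a point in $\mathcal D$. This has contractible components, indexed by $C\cdot C\in\Z$. The lemma follows.
\end{proof}

To finish the proof, fix a component of $\Lambda$ and let $B$ be the part of $\cZ_{<2c}$ over it. Let $l\in\{m,m-1\}$ have the parity of this component. The types occurring in $B$ are the non-negative numbers among $l,l-2,\dots$. So $B$ is empty if $l=-1$ and weakly contractible if $l=0$.

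Let $l\geq1$. By Lemma~\ref{lem:strata} and the Thom isomorphism, adjoining a stratum $\cZ_k$ with $k\geq2$ gives relative homology only in degrees $2k-2$ and $2k$. The strata missing from $B$ have codimension at least $2l+2$, so general position applies. We conclude that
\begin{equation}\label{eq:two}
H_i(B;\Z)=0\ \text{ for }i>2l,\qquad B\to\Omega S^3\ \text{ is $(2l+1)$-connected.}
\end{equation}
The inclusion $S^2_l\to\Omega S^3$ has the same two properties, and it lifts to $B$ up to homotopy because $\dim S^2_l=2l$. The lift is a homology isomorphism of simply connected spaces, hence a weak equivalence.

On $SO(3)$, the functional $L^+$ is a multiple of the Riemannian length. The based closed geodesics are the $k$-fold rotations. For $k\geq1$ they form a $2$-sphere, with $L^+=k/2$ and Morse--Bott index $2k-2$. By classical Morse theory, the corresponding component of $\Omega^cSO(3)$ is empty for $l=-1$, is contractible for $l=0$, and satisfies \eqref{eq:two} for $l\geq1$. By \eqref{eq:model}, its inclusion into the corresponding part of $\Omega^c\Ham(S^2)$ is therefore a weak equivalence as well. Both sublevel sets are metrizable Fr\'echet manifolds, so they have the homotopy type of CW complexes \cite{Pa}, and the weak equivalences above are homotopy equivalences. \qed

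\section{Four points near a line and arbitrarily short essential loops}\label{sec:short}

Fix distinct numbers $z_1,\dots,z_4\in\C$. For $t=(t_1,t_2)\in\C^2$, consider the points
\[
p_1=(z_1,0),\qquad p_2=(z_2,0),\qquad p_3=(z_3,t_1),\qquad p_4=(z_4,t_2)
\]
of $\C^2\subset\CP^2$. They are collinear only when $t=0$. Blowing up these four sections of $\C^2\times\CP^2\to\C^2$ gives a smooth family $\cX\to\C^2$ of complex surfaces $X_t$. Denote the line class by $\ell$, and the exceptional curves and their classes by $E_i$. Projection from $p_i(t)$ to the line at infinity is a holomorphic map $f_i:\cX\to\CP^1$. Put
\[
\Theta=f_1^*\sigma+f_2^*\sigma+f_3^*\sigma+f_4^*\sigma .
\]

\begin{lemma}\label{lem:curv}
For $t\neq0$, the restriction of $\Theta$ to $X_t$ is a K\"ahler form dual to $4\ell-E_1-E_2-E_3-E_4$. There is a constant $C$ such that, for all $0<|t|\leq1$, the horizontal lifts along $X_t$ of vectors $v,w\in\C^2$ satisfy
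\[
|\Theta(v^h,w^h)|\leq C\,|v|\,|w| .
\]
\end{lemma}

\begin{proof}
The form $f_i^*\sigma$ is dual to $\ell-E_i$. We check that $f=(f_1,\dots,f_4):X_t\to(\CP^1)^4$ is an immersion for $t\neq0$. At a point off the exceptional curves, $\ker df_i$ is tangent to the line through that point and $p_i$, and these four lines do not all coincide. At a point of $E_i$, the kernel of $df_i$ is transverse to $E_i$. For $k\neq i$, the kernel of $df_k$ is the tangent line of $E_i$, unless the point is the direction of the line $p_ip_k$. This exception cannot occur for all $k$.

Choose any smooth connection $v\mapsto\tilde v$ on $\cX\to\C^2$. By compactness, $|df(\tilde v)|\leq C_0|v|$ over the whole ball $|t|\leq1$, for the product metric on $(\CP^1)^4$. Since $df(TX_t)$ is a complex subspace, its symplectic complement equals its orthogonal complement. So $df(v^h)$ is the orthogonal projection of $df(\tilde v)$ to this complement. Hence $|df(v^h)|\leq C_0|v|$, and we may take $C=C_0^2$.
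\end{proof}

Let $t_*=(1,0)$, a point of the unit sphere $S^3\subset\C^2$, and set $X=(X_{t_*},\Theta)$. Parallel transport along the ray identifies $X_{rt_*}$ symplectically with $X$ for every $r>0$.

Let $N$ and $M=X\times N$ be as in Theorem~\ref{thm:short}. Let $j\in\{2,3\}$, let $s_0\in S^j$ be a base point, and let
\[
\phi:S^j\times N\to S^3,\qquad \phi(\{s_0\}\times N)=\{t_*\},
\]
be a smooth map. For $0<r\leq 1$ let $Q_r\to S^j\times N$ be the pull-back of $\cX$ by $r\phi$. It carries the closed form $\tau=\Theta+\omega_N$. We regard $Q_r$ as a bundle over $S^j$, with fibers $M_s$. Note that $(M_{s_0},\tau)$ is $M$ with its product form.

\begin{lemma}\label{lem:short}
For small $r$, the form $\tau$ is symplectic on each $M_s$. The clutching class of the symplectic fibration $Q_r\to S^j$ is the image in $\pi_{j-1}\Symp(M)$ of a class
\[
\alpha(\phi)\in\pi_{j-1}\Ham(M)=\pi_{j-2}\Omega\Ham(M).
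\]
This class does not depend on $r$, and is unchanged by homotopies of $\phi$ relative to $\{s_0\}\times N$. For every $\epsilon>0$ it is represented by a family of loops with $L<\epsilon$.
\end{lemma}

\begin{proof}
Let $V\subset TQ_r$ be the tangent bundle along the surfaces $X_t$. Its $\tau$-complement $V^\perp$ is identified with $TS^j\oplus TN$. Since $d(r\phi)=O(r)$, Lemma~\ref{lem:curv} gives
\begin{equation}\label{eq:small}
\tau|_{V^\perp}=\omega_N+O(r^2),
\end{equation}
uniformly on $Q_r$. So $\tau$ is symplectic on $M_s$ for small $r$. The horizontal lift of $v\in TS^j$ to $Q_r$ lies in $V^\perp$, and its $TN$-component is $O(r^2)|v|$. Therefore $\tau(v^h,w^h)=O(r^2)|v||w|$ for $v,w\in TS^j$.

Fix a smooth map $q:[0,1]^j\to S^j$ of degree one that sends a neighborhood of the boundary to $s_0$. Write its variables as $(b,\theta,\lambda)$, with $\lambda\in[0,1]^{j-2}$. Let $\gamma_\lambda(\theta)\in\Symp(M)$ be the holonomy along $b\mapsto q(b,\theta,\lambda)$. The map $(\theta,\lambda)\mapsto\gamma_\lambda(\theta)$ is the identity near the boundary of $[0,1]^{j-1}$, and it represents the clutching class.

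For fixed $\lambda$, pull $Q_r$ back to the $(b,\theta)$-square, and trivialize it by parallel transport in $b$ starting from $b=0$. Then
\[
\tau=\omega+\zeta\wedge d\theta+\kappa\,db\wedge d\theta ,
\]
where $\omega$ is the form of $M$, $\zeta$ is a vertical $1$-form vanishing at $b=0$, and $\kappa=\tau(\partial_b^h,\partial_\theta^h)=O(r^2)$. As $\tau$ is closed, $\partial_b\zeta=d_M\kappa$. At $b=1$, the form $\tau$ is the pull-back of $\omega$ by $(\theta,x)\mapsto\gamma_\lambda(\theta)x$. It follows that the loop $\gamma_\lambda$ is Hamiltonian, generated by the function
\[
\Big(\int_0^1\kappa\,db\Big)\circ\gamma_\lambda(\theta)^{-1}.
\]
Thus $L(\gamma_\lambda)=O(r^2)$, uniformly in $\lambda$.

Define $\alpha(\phi)$ to be the class of the family $\{\gamma_\lambda\}$. The family depends continuously on $r$ and on $\phi$, which gives the remaining claims.
\end{proof}

It remains to show that $\alpha(\phi)$ can be non-zero. When $N$ is a point, $j=3$ and $\phi=\id$, the reason is easy to picture. Holomorphic spheres in the classes $\ell-E_1-E_2-E_3$ and $\ell-E_1-E_2-E_4$ occur over the two components of a Hopf link in $S^3$. If the symplectic fibration extended over a four-ball, the loci where these spheres occur would have to meet. This is impossible, as the two classes have intersection number $-1$. The following argument avoids positivity of intersections, and so works in all dimensions.

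\begin{proposition}\label{prop:obstruction}
Let $\mu$ generate $H^3(S^3;\Z)$. Let $a\in H^{2n+j-3}(N;\R)$ be a product, possibly empty, of classes of degrees one and two. If $\alpha(\phi)$ is trivial in $\pi_{j-1}\Symp(M)$, then
\[
I(\phi,a):=\int_{S^j\times N}\phi^*\mu\cup a=0 .
\]
\end{proposition}

\begin{proof}
Let $\Delta=\{t_1=0\}\subset\C^2$. After a homotopy relative to $\{s_0\}\times N$, we may assume that $0$ is a regular value of $t_1\circ\phi$. Fix a small $r$, and extend $r\phi$ to a smooth map $\Phi:D^{j+1}\times N\to\C^2$ transverse to $\Delta$ and to $0$.

The pull-back $W_-=\Phi^*\cX$ is a smooth bundle over $D^{j+1}$, with fiber $M$ and boundary $Q_r$. By hypothesis $Q_r$ has a symplectic trivialization, which we take to be the identity over $s_0$. We use it to glue $W_+=D^{j+1}\times M$ to $W_-$. The result is a smooth bundle $W\to S^{j+1}$ with fiber $M$.

We shall study spheres in the class
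\[
\beta=\ell-E_1-E_2-E_3,\qquad \omega(\beta)=1,\quad c_1(\beta)=0 .
\]

\smallskip\noindent\emph{Step 1: spheres in $Q_r$.}
Fix a compatible almost complex structure $J_N$ on $N$. Define $J_s$ on $TM_s=V\oplus(V^\perp\cap TM_s)$ as the sum of the complex structure of $X_t$ and the lift of $J_N$. By \eqref{eq:small}, $\tau$ tames $J_s$ when $r$ is small.

The projection $M_s\to N$ is holomorphic. So a $J_s$-holomorphic sphere $u$ in class $\beta$ lies over a single point $y\in N$, in the surface $X_t$ with $t=r\phi(s,y)$. It is then the proper transform of a line through $p_1,p_2,p_3$. Such a line exists exactly when $t_1=0$. Thus the space of unparametrized $\beta$-spheres in the family $\{(M_s,J_s)\}$ is
\[
\Gamma=(t_1\circ\phi)^{-1}(0)\subset S^j\times N .
\]

This family is regular. Indeed, the normal bundle of $u$ in $X_t$ is $\mathcal O(-2)$, so $H^1(u^*TX_t)\cong\C$. The obstruction to deforming $u$ to first order with $t$ is a complex linear map $\C^2\to H^1(u^*TX_t)$. It vanishes on $\partial_{t_2}$. It does not vanish on $\partial_{t_1}$, since no affine function vanishes at $z_1$ and $z_2$ but not at $z_3$. So it is a non-zero multiple of $dt_1$.

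The linearized Cauchy--Riemann operator of $u$ in $M_s$ is triangular. Its diagonal blocks are the Dolbeault operators of $u^*TX_t$ and of the trivial bundle with fiber $T_yN$. The second block is onto, with kernel $T_yN$. Hence the parametrized operator has the same cokernel as
\[
d(t_1\circ\phi):T_sS^j\oplus T_yN\to\C ,
\]
and this map is onto. The diagonal blocks are complex linear. So the same reduction shows that the orientation of $\Gamma$ as a moduli space agrees, up to one overall sign, with its orientation as the zero set of $t_1\circ\phi$.

\smallskip\noindent\emph{Step 2: spheres in $W_+$.}
Extend $\{J_s\}$ to a generic family of $\omega$-tame almost complex structures on the fibers of $W_+$. The form $\omega$ has integer periods on spheres, and $\omega(\beta)=1$. So every holomorphic sphere in class $\beta$ is simple, and no bubbling can occur.

We apply transversality for families of simple curves, relative to the regular boundary family, and Gromov compactness (\cite[Chapters 3--5]{MS}; see also \cite[\S2]{B}). They show that the unparametrized $\beta$-spheres in the fibers of $W_+$ form a compact oriented manifold $\cM_+$ with boundary $\Gamma$. Its dimension is
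\[
\dim M-6+2c_1(\beta)+(j+1)=2n+j-1 .
\]
The universal curve is an $S^2$-bundle $\cC_+\to\cM_+$, with an evaluation map to $W_+$.

\smallskip\noindent\emph{Step 3: spheres in $W_-$.}
This step uses no symplectic form. Let $\cC_\Delta\subset\cX|_\Delta$ be the proper transform of the product of $\Delta$ with the line $p_1p_2$. This product contains the sections $p_1,p_2,p_3$, and meets the section $p_4$ transversally at one point, over $t=0$. So $\cC_\Delta$ is $\Delta\times\CP^1$ blown up at one point, with exceptional curve $E_4\subset X_0$. The map $\cC_\Delta\to\Delta$ has a single singular fiber $A\cup E_4$, where $A$ has class $\beta-E_4$.

Let $\cM_-=\Phi^{-1}(\Delta)$, and let $\cC_-\subset W_-$ be the pull-back of $\cC_\Delta$ to $\cM_-$. By the transversality of $\Phi$, both are smooth manifolds. By Step 1, they glue to $\cM_+$ and $\cC_+$ along $\Gamma$. We obtain closed oriented manifolds and maps
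\[
\pi:\cC\to\cM,\qquad \ev:\cC\to W,\qquad \dim\cC=\dim\cM+2=2n+j+1 .
\]
The fibers of $\pi$ are spheres in class $\beta$, except over $Z=\Phi^{-1}(0)$, where they are copies of $A\cup E_4$.

The submanifold $\mathcal E=Z\times E_4$ has codimension two in $\cC$. Let $e\in H^2(\cC;\R)$ be its dual class. Then $e$ has degree $-1$ on $E_4$, degree $1$ on $A$, and degree $0$ on the smooth fibers of $\pi$. Also, $Z$ is dual to the pull-back by $\Phi$ of the Thom class of $0\in\C^2$, so Stokes' theorem gives
\begin{equation}\label{eq:Z}
\int_Za=\pm I(\phi,a).
\end{equation}

\smallskip\noindent\emph{Step 4: a relation in $W$.}
We use real coefficients. Every class in $H^1(M)$ or $H^2(M)$ extends to $W$. To see this, consider the Wang differential $\partial:H^i(M)\to H^{i-j}(M)$. For degree reasons, only the case $i=j=2$ needs an argument. Let $d=n+2$, and suppose that $\xi\in H^2(M)$ has $\xi^d\neq0$. As $\partial$ is a derivation, $0=\partial(\xi^{d+1})=(d+1)\xi^d\,\partial\xi$, so $\partial\xi=0$. Such classes $\xi$ span $H^2(M)$.

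Choose $x,y_1,y_2\in H^2(W)$ extending the classes pulled back from the duals of $E_4$, $\ell-E_1$ and $\ell-E_2$ on $X$. Extend $a$ to a class $\tilde a\in H^*(W)$ by extending each of its factors. Since $W_-$ retracts to a fiber, $\tilde a|_{W_-}$ is the pull-back of $a$ from $N$.

We have $E_4\cdot E_4=-1$ and $(\ell-E_1)\cdot(\ell-E_2)=1$. So $x^2+y_1y_2$ restricts to zero on $M$. By the Wang sequence,
\begin{equation}\label{eq:rel}
x^2+y_1y_2=\eta\cup b ,
\end{equation}
where $\eta$ is pulled back from $H^{j+1}(S^{j+1})$ and $b\in H^{3-j}(W)$ has degree at most one.

\smallskip\noindent\emph{Step 5: integration over $\cC$.}
The fibers of $\pi$ are connected and simply connected. By the Leray spectral sequence, the subring $\pi^*H^*(\cM)$ therefore contains all classes of degree at most one on $\cC$. It also contains all classes of degree two that vanish on every component of every fiber.

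The classes $y_1$ and $y_2$, and the degree two factors of $\tilde a$, vanish on $\beta$, $A$ and $E_4$. The class $x$ takes the values $0$, $1$ and $-1$ on them, as does $e$. The composite $\cC\to W\to S^{j+1}$ factors through $\cM$. Hence
\[
\ev^*y_1,\quad \ev^*y_2,\quad \ev^*\tilde a,\quad \ev^*\eta,\quad \ev^*b,\quad \ev^*x-e
\]
all lie in $\pi^*H^*(\cM)$. Classes in this subring integrate to zero over $\cC$, because $\dim\cM<\dim\cC$.

Write $\ev^*x=e+\pi^*\xi$. Multiplying \eqref{eq:rel} by $\tilde a$ and integrating over $\cC$, we get
\[
0=\int_{\cC}(e+\pi^*\xi)^2\cup\ev^*\tilde a
=\int_{\mathcal E}(e+2\pi^*\xi)\cup a
=\int_{\mathcal E}e\cup a
=-\int_Za .
\]
The third equality holds because $\pi^*\xi\cup a$, restricted to $\mathcal E$, is pulled back from $Z$. The last holds because $e$ has degree $-1$ on $E_4$. Now \eqref{eq:Z} gives $I(\phi,a)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:short}]
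Precomposing $\phi$ with a based map $S^j\to S^j$ of degree $k$ multiplies both the clutching class of $Q_r$ and $I(\phi,a)$ by $k$. So by Proposition~\ref{prop:obstruction}, if $I(\phi,a)\neq0$ then $\alpha(\phi)$ has infinite order, even in $\pi_{j-1}\Symp(M)$. By Lemma~\ref{lem:short}, it remains only to choose $\phi$ and $a$ with $I(\phi,a)\neq0$.

For (1), take $j=3$, $s_0=t_*$, $\phi(s,y)=s$ and $a=[\omega_N]^n$.

For (2), we may assume by linearity that $u$ is integral, so that it is induced by a smooth map $\chi:N\to S^1$. Let $\phi_0:S^2\times S^1\to S^3$ be a smooth map of degree one sending $\{s_0\}\times S^1$ to $t_*$. Take $j=2$, $\phi(s,y)=\phi_0(s,\chi(y))$ and $a=v\cup[\omega_N]^{n-1}$. Then
\[
I(\phi,a)=\pm\int_Nu\cup v\cup[\omega_N]^{n-1}\neq0 . \qedhere
\]
\end{proof}

\section{Acknowledgements}
Several ideas used here come from earlier work. The passage between Hofer length, curvature and fibered symplectic forms is due to Polterovich \cite{P}; see also \cite{McD,S}. Averaging holomorphic curves to produce taming forms goes back to Gromov \cite{G}, and is a form of the inflation of Lalonde and McDuff. The comparison of spaces of forms with spaces of almost complex structures, and the stratification in Section 2, are fibered versions of the methods of Abreu--McDuff \cite{AM} and Abreu--Granja--Kitchloo \cite{AGK}.

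Families of symplectic forms that link a locus where a curve has zero area were introduced by Kronheimer \cite{K}. They were studied further in \cite{AM} and, for products, by Buse \cite{B}. The role of collinearity for four-fold blow-ups of the plane is worked out by Anjos, K\k{e}dra and Pinsonnault \cite{AKP}. The derivation argument in Step 4 is classical, and Step 5 is an elementary instance of the WDVV relation in a family.

\end{document}
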